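\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\LL}{\mathbb{L}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Brnr}{\mathrm{Br}_{\mathrm{nr}}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\br}{\mathbf{r}}

\title{Motives of Moduli Spaces of Quiver Representations\\ and Kac's Cell Conjecture}
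\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the motive of the classifying stack of $\PGL_8$ over $\CC$ is not the inverse of the motive of $\PGL_8$. We deduce that every wild quiver has moduli spaces whose motives are not polynomials in the Lefschetz motive, and that Kac's conjecture on cell decompositions fails for every wild quiver.
\end{abstract}

\noindent\emph{2020 Mathematics Subject Classification:} 14C15; 14D23; 14L24; 16G20

\section{Introduction}

The quotient map for a linear action of a reductive group has a most degenerate fibre, the nullcone. For representation spaces of quivers, G\"osmann and Reineke determined the motive of this fibre, that is, its class in the Grothendieck ring of complex varieties. It is always a polynomial in the Lefschetz motive $\LL$ \cite[Corollary~3.1]{GR}.

One expects the same of the quotient, and of the other spaces which parametrize isomorphism classes of quiver representations. Indeed, over finite fields both the absolutely stable \cite{Re} and the absolutely indecomposable \cite{Ka} representations are counted by polynomials. Kac proposed a geometric explanation: the set of isomorphism classes of indecomposables should decompose into affine spaces \cite[Conjecture~3]{Ka}. His first two conjectures, on the constant term and on the positivity of the counting polynomial, are now theorems \cite{CV,Ha,HLR}; see \cite{Go} for a nilpotent version of the first. Cells have been constructed in special cases, see for example \cite{KW}.

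If the entries of the dimension vector are coprime, the group which acts is special, and motives of free quotients are obtained by division. Otherwise one meets the classifying stacks of the groups $\PGL_n$, and with them the question, going back to \cite{BD,E1}, whether $[BG]=[G]^{-1}$ for every connected linear algebraic group $G$. This formula holds for special groups, for $\PGL_2$ and $\PGL_3$ \cite{Be}, for $\mathrm{SO}_n$ \cite{DY,TV}, and for $G_2$, $\mathrm{Spin}_7$ and $\mathrm{Spin}_8$ \cite{PT}. Its analogue $[BG]=1$ fails for some finite groups \cite{E2}, and the formula fails for a torus over certain non-closed fields \cite{Sc}. To our knowledge, no connected counterexample over $\CC$ was known.

Our first result is that $\PGL_8$ is such a counterexample (Theorem~\ref{main}). We also give the formula which replaces division by the group for an arbitrary dimension vector (Theorem~\ref{euclid}), and obtain infinitely many further counterexamples $\PGL_n$ (Corollary~\ref{pgln}).

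Our second result concerns an arbitrary wild quiver. For infinitely many dimension vectors, the motives of the moduli space of stable representations, of the moduli space of semistable representations, and of the set of isomorphism classes of indecomposables are not polynomials in $\LL$ (Theorem~\ref{moduli}). Thus Kac's conjecture is false for every wild quiver (Corollary~\ref{kac}). The result applies in particular to the quotient of the space of pairs of matrices by simultaneous conjugation.

Following Ekedahl \cite{E1,E2}, we detect all this by torsion in the cohomology of smooth projective varieties. The torsion comes from Saltman's unramified Brauer class on a field of multiplicative invariants of $(\ZZ/2)^3$ \cite{S1,S2}. As in \cite{Be}, we relate $\PGL_n$ to the normalizer of a maximal torus; the lattice which appears is that of Procesi \cite{Pr}, studied with Burnside ring methods in \cite{BL}. The difficulty is that Saltman's class lives on a proper subgroup, and its contribution could cancel against others that we are unable to compute. The new point is that a certain Burnside idempotent turns this class into a pole at a root of unity of order divisible by $7$, and that nothing else can have such a pole.

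The obstruction is invisible to point counts and to Hodge polynomials. It does not decide whether the moduli spaces are rational, and we obtain no information on cell decompositions for indivisible dimension vectors.

\section{The motive of the classifying stack of $\PGL_8$}\label{s2}

\subsection{Motives}

Varieties are quasi-projective over $\CC$, and may be reducible. As in \cite{GR}, we work in the ring
\[\MM=K_0(\mathrm{Var}_\CC)\big[\LL^{-1},(1-\LL^i)^{-1}: i\geq1\big].\]
Let $\Lambda\subset\MM$ be the subring generated by $\LL^{\pm1}$ and the $(1-\LL^i)^{-1}$. By \cite[Section~1]{E1}, every stack of finite type with affine stabilizers has a motive in $\MM$. It is additive for stratifications, and passing to a vector bundle of rank $r$, or to a torsor under one, multiplies it by $\LL^r$. If a linear algebraic group $\Gamma$ acts on a variety $Y$, we write $Y/\Gamma$ for the quotient stack, and $B\Gamma=\pt/\Gamma$. For any embedding $\Gamma\subset\GL_r$ we have
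\begin{equation}\label{quot}
[Y/\Gamma]=[\GL_r\times^\Gamma Y]\,/\,[\GL_r].
\end{equation}
We will use the following standard consequences, see also \cite{Br}.
\begin{enumerate}\itemsep=0pt
\item[(M1)] We have $[(\Gamma\times^{\Gamma'}Y)/\Gamma]=[Y/\Gamma']$ for a closed subgroup $\Gamma'$. A bijective equivariant morphism $Y\to Y'$ gives $[Y/\Gamma]=[Y'/\Gamma]$.
\item[(M2)] If $\Gamma$ acts freely, then $[Y/\Gamma]$ is the motive of a variety. If $\Gamma$ is special, for example an extension of a product of general linear groups by a unipotent group, then $[Y/\Gamma]=[Y]/[\Gamma]$.
\item[(M3)] If $U$ is unipotent, then $[Y/(U\rtimes\Gamma)]=\LL^{-\dim U}[Y/\Gamma]$.
\end{enumerate}

\subsection{The torsion defect}

Let $\Bbbk$ be $\QQ$ or $\FF_2$. The Poincar\'e polynomial $P_\Bbbk(X)=\sum_i\dim H^i(X,\Bbbk)\,t^i$ of smooth projective varieties is multiplicative and satisfies the blow-up relation. By \cite{Bi}, it extends to a ring homomorphism $K_0(\mathrm{Var}_\CC)\to\ZZ[t]$ with $\LL\mapsto t^2$, and thus to $\MM\otimes\QQ\to\QQ(t)$. We define the \emph{defect}
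\[\delta=P_{\FF_2}-P_\QQ\colon\ \MM\otimes\QQ\longrightarrow\QQ(t).\]
It is $\Lambda$-linear, with $\LL$ acting as $t^2$, and it vanishes on $\Lambda\otimes\QQ$. The defect of a variety is a polynomial.

The degree of a rational function is the degree of its numerator minus that of its denominator, and $O(t^k)$ denotes a function of degree at most $k$. For a finitely generated field $F$ over $\CC$, let $\Brnr(F)$ be its unramified Brauer group, which is the Brauer group of any smooth projective model. The following lemma is a variant of an observation in \cite{E2}.

\begin{Lemma}\label{lead}\quad
\begin{enumerate}\itemsep=0pt
\item[(a)] If $\dim Y-\dim\Gamma\leq u$, then $\delta[Y/\Gamma]=O(t^{2u-1})$.
\item[(b)] If $Y$ is irreducible and unirational of dimension $u$, then
\[\delta[Y]=\dim_{\FF_2}\Brnr(\CC(Y))[2]\cdot t^{2u-2}+O(t^{2u-3}).\]
\end{enumerate}
\end{Lemma}

\begin{proof}
By \eqref{quot}, it suffices to prove (a) for trivial $\Gamma$. Then $[Y]$ is a linear combination of motives of smooth projective varieties of dimension at most $u$, and for these the coefficients of $t^{2u}$ in $P_{\FF_2}$ and $P_\QQ$ agree.

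By (a), we can assume in (b) that $Y$ is smooth and projective. It is then simply connected with $H^2(Y,\mathcal O_Y)=0$, so $\mathrm{Br}(Y)$ is the torsion subgroup of $H^3(Y,\ZZ)$. By the universal coefficient theorem, the coefficients of $1$, $t$, $t^2$ in $\delta[Y]$ are $0$, $0$, $\dim\mathrm{Br}(Y)[2]$. Now apply Poincar\'e duality.
\end{proof}

\begin{Definition}
We call $\xi\in\MM\otimes\QQ$ \emph{harmless} if $\delta(\xi)$ has no pole at a root of unity of order divisible by $7$.
\end{Definition}

The harmless elements form a $\QQ$-vector space which contains $\Lambda$ and the motives of all varieties. It is stable under multiplication by $\LL^{\pm1}$, and by $(\LL^d-1)^{-1}$ if $7\nmid d$.

\subsection{A pole}

Let $\Omega=\{1,\dots,8\}$, and let $\Omega^{(2)}$ be the set of the $56$ ordered pairs of distinct elements of $\Omega$. Let $T\subset\PGL_8$ be the diagonal torus, with normalizer $T\rtimes S_8$. We denote by $\ft$ the space of traceless diagonal matrices, and by $\ft^\circ\subset\ft$ the open subset where the eigenvalues are distinct.

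For a subgroup $W\subset S_8$, let $\mathbb B(W)$ be the Burnside ring of finite $W$-sets, with rational coefficients. Sending $X$ to the function $H\mapsto|X^H|$ identifies $\mathbb B(W)$ with the ring of all $\QQ$-valued functions on conjugacy classes of subgroups of $W$. For a $(T\rtimes W)$-variety $Y$, we define a linear map
\[I_W(Y,\_)\colon\ \mathbb B(W)\to\MM\otimes\QQ,\qquad I_W(Y,X)=[(Y\times X)/(T\rtimes W)].\]
It is additive in $Y$, and replacing $Y$ by an equivariant vector bundle of rank $r$ over $Y$ multiplies it by $\LL^r$. We write $I=I_{S_8}$.

\begin{Lemma}\label{vanish}
Suppose that $Y$ is a disjoint union of finitely many $T$-stable locally closed subsets $Y_i$, permuted by $W$ with stabilizers $W_i$. If $x\in\mathbb B(W)$ vanishes on all subgroups of all the $W_i$, then $I_W(Y,x)=0$.
\end{Lemma}

\begin{proof}
By (M1), $I_W(Y,x)$ is the sum of the $I_{W_i}(Y_i,x|_{W_i})$ over representatives of the orbits, and the restrictions $x|_{W_i}$ are zero.
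\end{proof}

Let $\varepsilon\in\mathbb B(S_8)$ be the characteristic function of the doubly transitive subgroups. Such a group preserves no proper non-empty subset of $\Omega$ or of $\Omega^{(2)}$, and no non-trivial partition of $\Omega$. Lemma~\ref{vanish} thus applies to $\varepsilon$ whenever the pieces $Y_i$ are indexed by objects of these kinds.

Let $V=\bigoplus_{i\in\Omega}V_i$ be the space of $8\times8$ matrices with zero diagonal, decomposed into rows. The group $T\rtimes S_8$ acts on it by conjugation.

\begin{Lemma}\label{denom}
We have $I(\ft^\circ,\varepsilon)=(\LL^7-1)\,I(\pt,\varepsilon)$, and
\[\frac{\LL^{56}-1}{\LL^8-1}\cdot I(\ft^\circ,\varepsilon)\]
is a rational linear combination of motives of varieties.
\end{Lemma}

\begin{proof}
We decompose $\ft$ according to the partition of $\Omega$ into sets of equal eigenvalues. Only $\{0\}$ and $\ft^\circ$ contribute, so $\LL^7I(\pt,\varepsilon)=I(\pt,\varepsilon)+I(\ft^\circ,\varepsilon)$.

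Let $V^\times=\prod_i(V_i\setminus0)$. Decomposing $V$ according to the set of non-zero rows gives
\[(\LL^{56}-1)\,I(\ft^\circ,\varepsilon)=I(\ft^\circ\times V^\times,\varepsilon).\]
Let $X=\prod_i\PP(V_i)$. The sum of the eight tautological line bundles is an equivariant vector bundle on $X$, and $V^\times$ is the subset of its total space where all eight components are non-zero. In the same way we obtain
\[(\LL^8-1)\,I(\ft^\circ\times X,\varepsilon)=I(\ft^\circ\times V^\times,\varepsilon).\]
Finally, we decompose $X$ according to the subset of $\Omega^{(2)}$ on which the coordinates are non-zero. This shows $I(\ft^\circ\times X,\varepsilon)=I(\ft^\circ\times X^\circ,\varepsilon)$, where $X^\circ$ is the locus on which no coordinate vanishes.

If $\mathrm{diag}(t_1,\dots,t_8)$ fixes a point of $X^\circ$, then for every $i$ all $t_j$ with $j\neq i$ are equal. So $T$ acts freely on $X^\circ$. Since $S_8$ acts freely on $\ft^\circ$, the group $T\rtimes S_8$ acts freely on $\ft^\circ\times X^\circ$, and (M2) finishes the proof.
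\end{proof}

\begin{Lemma}\label{brauer}
We have $\delta\,I(\pt,\varepsilon)=\frac27\,t^{-16}+O(t^{-17})$.
\end{Lemma}

\begin{proof}
The character lattice $\hat T$ is the kernel of the sum map $\ZZ[\Omega]\to\ZZ$. The torus $T$ acts freely on the open torus of $V$, and the character lattice $M$ of the quotient is given by
\begin{equation}\label{lattice}
0\to M\to\ZZ\big[\Omega^{(2)}\big]\to\hat T\to0,\qquad e_{ij}\mapsto e_i-e_j.
\end{equation}
The action of $S_8$ on $M$ is faithful, because $M$ contains all $e_{ij}+e_{ji}$. Let $F=\CC(V)^T=\CC(M)$. For $W\subset S_8$, the group $T\rtimes W$ acts freely on a dense open subset of $V$, and the quotient is a unirational variety of dimension $49$ with function field $F^W$. Applying Lemma~\ref{lead} to $[V/(T\rtimes W)]=\LL^{56}[B(T\rtimes W)]$, we find
\[\delta\,I(\pt,S_8/W)=b(W)\,t^{-16}+O(t^{-17}),\qquad b(W)=\dim_{\FF_2}\Brnr\big(F^W\big)[2].\]
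We extend $S_8/W\mapsto b(W)$ to a linear form $b$ on $\mathbb B(S_8)$, and have to show that $b(\varepsilon)=2/7$.

Restriction and corestriction preserve unramified classes, so $W\mapsto\Brnr(F^W)[2]$ is a cohomological Mackey functor over $\FF_2$. By \cite{Yo}, such a functor is an additive functor on permutation modules. Hence $b(X)$ depends only on the module $\FF_2[X]$. By Conlon's theorem \cite{Co}, this module is determined by the numbers $|X^H|$ for those subgroups $H$ which are cyclic modulo their largest normal $2$-subgroup $O_2(H)$. So $b(x)$ depends only on the values of $x$ on these subgroups.

Suppose that such an $H$ is doubly transitive. Then $O_2(H)\neq1$, and a minimal normal subgroup $A$ of $H$ inside $O_2(H)$ is elementary abelian and acts simply transitively. Thus $A\cong\FF_2^3$, and $H/A\subset\GL_3(\FF_2)$ is transitive on the non-zero vectors. It follows that $O_2(H/A)=1$, so $H/A$ is cyclic, and necessarily of order $7$. We conclude that $H$ is conjugate to the affine group $A\rtimes C$ of the field $\FF_8$, where $C=\FF_8^*$.

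We may therefore replace $\varepsilon$ by the characteristic function of the conjugacy class of $H=A\rtimes C$. The normalizer of $H$ has order $168$. The M\"obius function of the subgroup lattice of $H$ takes the value $1$ at $H$, the value $-1$ at $A$ and at the eight conjugates of $C$, the value $8$ at the trivial group, and vanishes elsewhere. The idempotent formula \cite{Gl} gives
\begin{equation}\label{beps}
b(\varepsilon)=\tfrac1{168}\big(56\,b(H)-8\,b(A)-56\,b(C)+8\,b(1)\big).
\end{equation}
Since $F$ is rational, $b(1)=0$. Since $|C|$ is odd, restriction is injective on $2$-torsion, so $b(C)=0$.

For $A$ we use Saltman's theorem \cite{S2}, see also \cite{CS}: if a finite group $A$ acts faithfully on a lattice $M$, then $\Brnr(\CC(M)^A)$ consists of the classes in $H^2(A,\CC^*\oplus M)$ which vanish on all abelian subgroups $A'$ generated by two elements. In our case $H^2(A,\CC^*)$ is the group of alternating forms on $A$, and contributes nothing. The middle term of \eqref{lattice} and $\ZZ[\Omega]$ are free $\ZZ A$-modules. Hence
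\[H^2(A',M)=H^1\big(A',\hat T\big)=\ZZ/|A'|\]
for all $A'\subset A$, and the restriction maps are the natural surjections. So $\Brnr(F^A)=4\ZZ/8\ZZ$, and $b(A)=1$. As $[H:A]$ is odd, $\Brnr(F^H)[2]$ is the space of $C$-invariants in $\Brnr(F^A)[2]\cong\FF_2$, so $b(H)=1$. Now \eqref{beps} gives $b(\varepsilon)=48/168=2/7$.
\end{proof}

\begin{Proposition}\label{pole}
The element $I(\ft^\circ,\varepsilon)$ is not harmless.
\end{Proposition}

\begin{proof}
By Lemmas~\ref{denom} and~\ref{brauer}, its defect is a non-zero rational function of degree $-2$, so it has a pole. By Lemma~\ref{denom}, all its poles are roots of $(t^{112}-1)/(t^{16}-1)$, and these have order divisible by $7$.
\end{proof}

\subsection{Harmless strata}

\begin{Lemma}\label{torus}
Let $\Gamma$ contain a torus $D$ as a normal subgroup of finite index prime to $7$. If $Y$ is a $\Gamma$-variety all of whose stabilizers lie in $D$, then $[Y/\Gamma]$ is harmless.
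\end{Lemma}

\begin{proof}
Only finitely many subgroups of $D$ occur as stabilizers, and $\Gamma$ permutes the corresponding strata. By (M1), we can assume that all points have the same stabilizer $H$, which is normal in $\Gamma$. We use noetherian induction on $H$. The case $H=1$ is (M2).

Otherwise, choose a character of $D$ which is non-trivial on $H$, and let $E$ be the induced representation of $\Gamma$. Its dimension $d=[\Gamma:D]$ is prime to $7$, and $E^H=0$ because $H$ is normal. We have
\[(\LL^d-1)[Y/\Gamma]=[(Y\times(E\setminus0))/\Gamma],\]
and all stabilizers on the right are proper subgroups of $H$.
\end{proof}

\begin{Lemma}\label{rss}
The element $I(\ft^\circ,1-\varepsilon)$ is harmless.
\end{Lemma}

\begin{proof}
A subgroup of $S_8$ of order divisible by $7$ contains a $7$-cycle. So it is either doubly transitive, or has two orbits, of sizes $7$ and $1$. Thus $1-\varepsilon=\varepsilon'+\varepsilon''$, where $\varepsilon'$ is the characteristic function of the subgroups of the second kind, and $\varepsilon''$ is that of the subgroups of order prime to~$7$. The latter family is closed under taking subgroups, so $\varepsilon''$ is a linear combination of sets $S_8/W$ with $7\nmid|W|$. By Lemma~\ref{torus}, $I(\ft^\circ,\varepsilon'')$ is harmless.

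The element $\varepsilon'$ is induced from the characteristic function $\eta\in\mathbb B(S_7)$ of the transitive subgroups, so $I(\ft^\circ,\varepsilon')=I_{S_7}(\ft^\circ,\eta)$. If a partition of $\Omega$ is preserved by a transitive subgroup of $S_7$, then either it is discrete, or $1,\dots,7$ lie in one part. The second case defines a line in $\ft$, and Lemma~\ref{vanish} gives
\[I_{S_7}(\ft^\circ,\eta)=(\LL^7-\LL)\,I_{S_7}(\pt,\eta).\]
Next, $T\rtimes S_7=\Gm^7\rtimes S_7$ acts on $\CC^7$ by monomial matrices. Again by Lemma~\ref{vanish},
\[(\LL^7-1)\,I_{S_7}(\pt,\eta)=I_{S_7}\big((\CC^*)^7,\eta\big),\]
and $I_{S_7}((\CC^*)^7,S_7/W)=[BW]$ by (M1).

Let $X$ be the $S_7$-set of all subsets of $\{1,\dots,7\}$. A group with $k$ orbits has $2^k$ fixed points in $X$, so $\eta$ is a polynomial in $X$. It is therefore a linear combination of sets $S_7/W$ in which $W$ is a product of symmetric groups, and for these $[BW]=1$ by \cite{E2}. Thus $I(\ft^\circ,\varepsilon')\in\Lambda\otimes\QQ$.
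\end{proof}

\begin{Definition}
A \emph{block datum} consists of a non-empty finite set $J$, positive integers $n_j$ for $j\in J$, a finite group $\Sigma$ acting on $J$ and preserving the $n_j$, and a variety $Z$ with a free action of $\Sigma$. Its group is
\[\Gamma=\Big(\prod_{j\in J}\GL_{n_j}\rtimes\Sigma\Big)\Big/\Gm,\]
where $\Gm$ is the diagonal subgroup of scalars. This group acts on $Z$ through $\Sigma$. We call $[Z/\Gamma]$ the motive of the datum, and $\sum_jn_j^2$ its size.
\end{Definition}

\begin{Lemma}\label{jordan}
Given a block datum, let $O\subset J$ be a $\Sigma$-orbit on which $n_j=n\geq2$. Then
\[\big(\LL^{|O|(n^2-1)}-1\big)\,[Z/\Gamma]\]
is a finite sum of motives of block data of smaller size, multiplied by powers of $\LL$. In each of them, the largest block is at most $\max_jn_j$, and the finite group is an extension of a subgroup of $\Sigma$ by a product of symmetric groups of degree at most $n$.
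\end{Lemma}

\begin{proof}
The displayed element is the motive of $(Z\times(E\setminus0))/\Gamma$, where $E=\bigoplus_{j\in O}\mathfrak{sl}_n$. The \emph{type} of $x=(x_j)_j\in E$ records the Jordan normal form of each $x_j$, except for the values of its distinct eigenvalues. The group $\Sigma$ permutes the types. Choose a representative of an orbit of non-zero types, and label its eigenvalues.

Let $Z_1$ be the variety of all assignments of values to the labels which are distinct for each fixed $j$ and give trace zero. We view $Z_1$ as a set of tuples of Jordan matrices. Let $\Sigma'$ be the group of pairs consisting of $\sigma\in\Sigma$ and a permutation of the labels which covers $\sigma$ and preserves the sizes of the Jordan blocks. It is an extension as stated, and acts freely on $Z'=Z\times Z_1$.

The centralizer of a Jordan matrix is the semidirect product of a unipotent group and one factor $\GL_{n'}$ for every Jordan block which occurs with multiplicity $n'>0$. It is the same for all points of $Z_1$. Hence the stabilizer of $Z_1$ in $\Gamma$ is $U\rtimes\Gamma'$, where $U$ is unipotent and $\Gamma'$ is the group of a block datum with finite group $\Sigma'$. Its blocks are the $n_j$ for $j\notin O$ and the multiplicities $n'$. Its size is smaller, since some $x_j$ is not scalar.

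By the uniqueness of the Jordan normal form, the disjoint union of the varieties $\Gamma\times^{U\rtimes\Gamma'}Z'$ maps bijectively to $Z\times(E\setminus0)$. By (M1) and (M3), each of them contributes $\LL^{-\dim U}[Z'/\Gamma']$.
\end{proof}

\begin{Lemma}\label{small}
The motive of a block datum with $7\nmid|\Sigma|$ and all $n_j\leq5$ is harmless.
\end{Lemma}

\begin{proof}
If all $n_j=1$, this follows from Lemma~\ref{torus}. Otherwise we use Lemma~\ref{jordan} and induction on the size. The new data again satisfy the hypotheses, and neither $|O|$ nor $n^2-1\in\{3,8,15,24\}$ is divisible by $7$.
\end{proof}

\subsection{The counterexample}

\begin{Theorem}\label{main}
We have $\delta[B\PGL_8]\neq0$. In particular, $[B\PGL_8]$ does not belong to $\Lambda$, and
\[[B\PGL_8]\neq[\PGL_8]^{-1}.\]
\end{Theorem}

\begin{proof}
The proof of Lemma~\ref{jordan} writes $(\LL^{63}-1)[B\PGL_8]$ as a sum over the non-zero types in $\mathfrak{sl}_8$. The type with eight distinct eigenvalues contributes
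\[[\ft^\circ/(T\rtimes S_8)]=I(\ft^\circ,\varepsilon)+I(\ft^\circ,1-\varepsilon),\]
which is not harmless by Proposition~\ref{pole} and Lemma~\ref{rss}. It suffices to show that the contributions $\LL^{-\dim U}[Z'/\Gamma']$ of all other types are harmless.

For these types $7\nmid|\Sigma'|$, since seven eigenvalues of equal multiplicity only occur when all eigenvalues are simple. By Lemma~\ref{small}, we only have to consider types in which some Jordan block has multiplicity $6$ or $7$. The list of multiplicities is then $(7,1)$, $(6,1)$, $(6,2)$ or $(6,1,1)$.

In the first two cases $\Gamma'$ is $\GL_7$ or $\GL_6$, and $Z'$ is $\CC^*$ or a point. So the contribution lies in $\Lambda$.

In the last two cases $\Gamma'=(\GL_6\times H)/\Gm$, where $H$ is $\GL_2$ or its subgroup of monomial matrices. We put $Y=\GL_2\times^HZ'$ and $\Gamma_k=(\GL_k\times\GL_2)/\Gm$, so that $[Z'/\Gamma']=[Y/\Gamma_6]$. The group $\Gamma_6$ has two non-zero orbits in $\mathrm{Hom}(\CC^2,\CC^6)$. The stabilizer of a map of rank one is an extension of $\GL_5\times\Gm$ by a unipotent group of dimension $6$. The stabilizer of a map of rank two is $\mathbb G_a^8\rtimes\Gamma_4$. By (M1)--(M3),
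\[(\LL^{12}-1)[Y/\Gamma_6]=\frac{[Y]}{\LL^6(\LL-1)[\GL_5]}+\LL^{-8}\big[Z'/((\GL_4\times H)/\Gm)\big].\]
The first summand is harmless because $7$ divides none of $1,\dots,5$. The second is harmless by Lemma~\ref{small}. This finishes the proof.
\end{proof}

\section{A formula for arbitrary dimension vectors}\label{s3}

\subsection{The recursion}

For a tuple $\dd=(d_1,\dots,d_s)$ of non-negative integers, not all zero, we put
\[G_\dd=\prod_i\GL_{d_i},\qquad PG_\dd=G_\dd/\Gm,\qquad\beta(\dd)=[BPG_\dd].\]
Let $g_k(y)=\prod_{i=0}^{k-1}(y^k-y^i)$. For $e\geq1$ and $m\geq0$, we define elements of $\Lambda$ by
\[\beta_e(m)=\begin{cases}g_{m/e}\big(\LL^{e^2}\big)^{-1}&\text{if }e\mid m,\\0&\text{otherwise,}\end{cases}\qquad\beta_e(\dd)=\prod_i\beta_e(d_i).\]

\begin{Theorem}\label{euclid}
There are unique elements $\mu_e\in\MM$ for $e\geq1$ such that, for all $\dd$,
\[\beta(\dd)=\sum_{e\mid\gcd(\dd)}\mu_e\,\beta_e(\dd).\]
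\end{Theorem}

We have $\mu_1=\LL-1$, so the term for $e=1$ is $[PG_\dd]^{-1}$. The term for $e>1$ can be thought of as the contribution of central division algebras of degree $e$.

\begin{proof}
Since $\beta_n(n)$ is a unit, the case $\dd=(n)$ defines $\mu_n$ recursively. Suppose that $\dd=(a,b,\dd')$ with $a,b>0$. The stabilizer in $\GL_a\times\GL_b$ of a linear map $\CC^a\to\CC^b$ of rank $r$ is the semidirect product of $G_{(r,a-r,b-r)}$ and a unipotent group of dimension $r(a+b-2r)$. Decomposing $\mathrm{Hom}(\CC^a,\CC^b)$ by rank, we find
\begin{equation}\label{rank}
(\LL^{ab}-1)\,\beta(a,b,\dd')=\sum_{r=1}^{\min(a,b)}\LL^{-r(a+b-2r)}\,\beta(r,a-r,b-r,\dd').
\end{equation}
Each $\beta_e$ satisfies the same identity. If $e$ does not divide both $a$ and $b$, all terms vanish. If it does, only the terms with $e\mid r$ remain, and the identity counts the matrices of size $b/e\times a/e$ over a field with $y$ elements by their rank, with $y$ replaced by $\LL^{e^2}$. The tuples on the right of \eqref{rank} have smaller sum than $\dd$, so the claim follows by induction.
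\end{proof}

\subsection{Odd divisors}

\begin{Lemma}\label{odd}
If $Y\to S$ is a Severi--Brauer scheme of relative dimension $\nu-1$ over a variety, and $\nu$ is odd, then $\delta[Y]=\delta([\PP^{\nu-1}][S])$.
\end{Lemma}

\begin{proof}
By additivity, we can assume that $S$ is smooth and connected, and that $Y$ becomes trivial over a finite \'etale cover $S'\to S$ of odd degree. We use the triangulated category of geometric motives \cite{Vo} with coefficients in $\ZZ_{(2)}$. The powers of $c_1(\omega_{Y/S})$ define a morphism
\[M(Y)\longrightarrow\bigoplus_{i=0}^{\nu-1}M(S)(i)[2i].\]
The corresponding morphism for $S'$ is an isomorphism by the projective bundle formula, since $\omega_{\PP^{\nu-1}}=\mathcal O(-\nu)$ and $\nu$ is a unit. By the transfer for $S'\to S$ and the projection formula, the morphism for $S$ is a retract of the one for $S'$. So it is an isomorphism as well. Dualizing gives the same decomposition for the motives with compact support $M^c$.

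By \cite{Bo}, the Grothendieck group of geometric motives equals that of Chow motives. Hence $P_\QQ$ and $P_{\FF_2}$ are defined on it, and by additivity they send $M^c(S)$ to their values at $[S]$. The lemma follows.
\end{proof}

\begin{Proposition}\label{twopower}
We have $\delta(\mu_e)=0$ unless $e$ is a power of $2$.
\end{Proposition}

\begin{proof}
Let $n\geq1$, and let $k$ be the largest power of $2$ dividing $n$. Then $\nu=\binom nk$ is odd. Let $\Pi$ be the space of lines in $\bigwedge^k\CC^n$. We claim that
\begin{equation}\label{claim}
[\Pi/\PGL_n]=[\PP^{\nu-1}]\sum_{e\mid k}\mu_e\,\beta_e(n).
\end{equation}
By \eqref{quot} and Lemma~\ref{odd}, the left-hand side has the same defect as $[\PP^{\nu-1}]\beta(n)$. So \eqref{claim} and Theorem~\ref{euclid} imply that the sum of $\delta(\mu_e\beta_e(n))$, taken over the divisors $e$ of $n$ which are not powers of $2$, vanishes. The proposition then follows by induction on $n$.

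To prove \eqref{claim}, let $S$ be a variety with a $\PGL_n$-torsor. A twisted bundle on $S$ is a vector bundle of weight one on the $\Gm$-gerbe of liftings of the torsor to $\GL_n$. We calculate in the Grothendieck ring of stacks over $S$, in which the product is the fibre product. Let $v_m$ be the class of the stack of twisted bundles of rank $m$.

Suppose that $S$ carries a twisted bundle $E$ of rank $k$, and let $f_r$ be the class of the scheme of its subbundles of rank $r$. Thus $v_0=f_0=f_k=1$. The stack of maps $\varphi\colon E'\to E$, with $E'$ twisted of rank $m$, is a vector bundle of rank $mk$ over the stack of the $E'$. A map of rank $r$ is given by its image, its kernel, and an extension of the former by the latter. The stack of such extensions is the classifying stack of a vector bundle of rank $r(m-r)$. Hence
\begin{equation}\label{grass}
\LL^{mk}v_m=\sum_{r=0}^m\LL^{-r(m-r)}f_r\,v_{m-r}\qquad(1\leq m\leq k).
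\end{equation}
Solving recursively for the $f_m$, we obtain
\begin{equation}\label{one}
1=f_k=\sum_\br c_\br\,v_{r_1}\cdots v_{r_l},
\end{equation}
where $\br=(r_1,\dots,r_l)$ ranges over the partitions of $k$, and the $c_\br\in\ZZ[\LL^{\pm1}]$ do not depend on $S$. Moreover,
\begin{equation}\label{eval}
\sum_\br c_\br\,\beta_e(\br)=\begin{cases}1&\text{if }e\mid k,\\0&\text{otherwise.}\end{cases}
\end{equation}
In the second case every summand vanishes. In the first case, counting matrices by rank shows that \eqref{grass} holds for $v_m=\beta_e(m)$, with $f_r$ equal to the Gaussian binomial coefficient $\left[{k/e\atop r/e}\right]$ at $\LL^{e^2}$ if $e\mid r$, and equal to zero otherwise.

Now choose an embedding of $\PGL_n$ into some $\GL_h$, and take $S=\GL_h\times^{\PGL_n}\Pi$. The tautological line bundle has weight $k$, so the Brauer class of the torsor is killed by $k$. At every point of the scheme $S$, its index is therefore a power of $2$ dividing $n$, and thus divides $k$. So $S$ has a stratification with a twisted bundle of rank $k$ on each stratum, and \eqref{one} gives
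\[[\Pi/\PGL_n]=\sum_\br c_\br\,\big[\Pi/PG_{(n,\br)}\big].\]
Twisting $\bigwedge^k\CC^n$ by the inverse determinants of all the $\GL_{r_i}$ makes it a representation of $PG_{(n,\br)}$. Hence $[\Pi/PG_{(n,\br)}]=[\PP^{\nu-1}]\beta(n,\br)$. Theorem~\ref{euclid} and \eqref{eval} now yield \eqref{claim}.
\end{proof}

\subsection{Large dimension vectors}

\begin{Theorem}\label{large}
Let $j\geq3$ and $s\geq1$. There are integers $\kappa$ and $K$ with the following property. If $\dd=(d_1,\dots,d_s)$ has all $d_i\geq K$, and $2^j$ is the largest power of $2$ dividing $\gcd(\dd)$, then $\delta\beta(\dd)$ is non-zero of degree $\kappa-2\sum_id_i^2$.
\end{Theorem}

\begin{proof}
We use the Pochhammer symbol $(x)_k=(1-x)\cdots(1-x^k)$, so that $g_k(y)=y^{k^2}(y^{-1})_k$. By Theorem~\ref{euclid} and Proposition~\ref{twopower},
\[t^{2\sum_id_i^2}\,\delta\beta(\dd)=\sum_{e\mid2^j}\delta(\mu_e)\prod_{i=1}^s\big(t^{-2e^2}\big)_{d_i/e}^{-1}.\]
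As all $d_i$ tend to infinity, this converges in $\QQ((t^{-1}))$ to
\[\Theta=\sum_{e\mid2^j}\delta(\mu_e)\,\big(t^{-2e^2}\big)_\infty^{-s}.\]
It suffices to prove $\Theta\neq0$; then $\kappa$ is its degree. By Theorems~\ref{main} and~\ref{euclid}, $\delta(\mu_e)\neq0$ for some divisor $e$ of $8$. All summands of $\Theta$ are meromorphic for $|t|>1$. For real $t\searrow1$, we have the classical estimate
\[\log\big(t^{-2e^2}\big)_\infty^{-1}\sim\frac{\pi^2}{12e^2\log t},\]
while a non-zero rational function behaves like a power of $t-1$. So the summand for the smallest $e$ with $\delta(\mu_e)\neq0$ dominates all others.
\end{proof}

\begin{Corollary}\label{pgln}
For every $j\geq3$, we have $[B\PGL_n]\neq[\PGL_n]^{-1}$ for all sufficiently large odd multiples $n$ of $2^j$.
\end{Corollary}

\section{Applications and examples}\label{s4}

\subsection{Quiver representations and their moduli spaces}

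Let $Q$ be a connected finite quiver with set of vertices $Q_0$. We denote its Euler form by
\[\langle\dd,\mathbf e\rangle=\sum_{i\in Q_0}d_ie_i-\sum_{\alpha\colon i\to j}d_ie_j,\]
and put $(\dd,\mathbf e)=\langle\dd,\mathbf e\rangle+\langle\mathbf e,\dd\rangle$ and $q(\dd)=\langle\dd,\dd\rangle$. The coordinate vector of a vertex $i$ is $\bi$. The group $PG_\dd$ acts on the space $R_\dd$ of representations of dimension vector $\dd$, and
\[\dim R_\dd-\dim PG_\dd=1-q(\dd).\]

We use Schofield's canonical stability $\theta(\ba)=\langle\dd,\ba\rangle-\langle\ba,\dd\rangle$ \cite{Sch}. A representation is stable (semistable) if $\theta(\ba)<0$ (respectively $\theta(\ba)\leq0$) for the dimension vectors $\ba$ of all its proper non-zero subrepresentations. Let $M_\dd^{\rm st}\subset M_\dd^{\rm sst}$ be the moduli spaces of \cite{Ki}. The first is the free quotient of the stable locus by $PG_\dd$. The second parametrizes direct sums of stable representations on whose dimension vectors $\theta$ vanishes. It is projective if $Q$ is acyclic. If $Q$ is symmetric, then $\theta=0$, and $M_\dd^{\rm sst}$ is the affine quotient of $R_\dd$.

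The indecomposable representations form a constructible subset of $R_\dd$. By Rosenlicht's theorem, it is a finite disjoint union of locally closed $G_\dd$-stable subsets which admit geometric quotients. We define $[\mathrm{Ind}_\dd]$ as the sum of the motives of these quotients. It is independent of the choices, since bijective morphisms preserve motives.

By a \emph{cell decomposition} we mean a partition of the set of indecomposables into finitely many locally closed subsets, each of which admits a surjective morphism to an affine space whose fibres are the $G_\dd$-orbits. Kac's conjecture predicts that one always exists. If it does, then $[\mathrm{Ind}_\dd]$ is a sum of powers of $\LL$.

\subsection{Applications}

The dimension estimates in the next two lemmas are quantitative versions of arguments of Kac for the fundamental region, compare \cite{KR}. For $\sum_id_i\geq2$, we define
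\[c(\dd)=\min\{-(\ba,\dd-\ba):0\leq\ba\leq\dd,\ \ba\neq0,\ \ba\neq\dd\}.\]

\begin{Lemma}\label{approx}
Suppose that $c=c(\dd)\geq2$, and let $\xi$ be one of $[M_\dd^{\rm st}]$, $[M_\dd^{\rm sst}]$, $[\mathrm{Ind}_\dd]$. Then
\[\delta(\xi)=t^{2\dim R_\dd}\,\delta\beta(\dd)+O\big(t^{2-2q(\dd)-c}\big).\]
\end{Lemma}

\begin{proof}
We have $[R_\dd/PG_\dd]=\LL^{\dim R_\dd}\beta(\dd)$. By Lemma~\ref{lead}(a), it suffices to show that $R_\dd/PG_\dd$, $M_\dd^{\rm sst}$ and $\mathrm{Ind}_\dd$ differ from $M^{\rm st}_\dd$ by pieces of dimension at most $u=1-q(\dd)-c/2$.

The representations with a subrepresentation of dimension vector $\ba$ form the image of a vector bundle over a product of Grassmannians, of total dimension $\dim R_\dd+\langle\ba,\dd-\ba\rangle$. If $\theta(\ba)\geq0$, then $\langle\ba,\dd-\ba\rangle\leq\frac12(\ba,\dd-\ba)\leq-c/2$. So the complement of the stable locus has codimension at least $c/2$. This proves the bound for $R_\dd/PG_\dd$.

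For a decomposition $\dd=\dd^1+\dots+\dd^p$ into $p\geq2$ non-zero parts, we have
\begin{equation}\label{parts}
\sum_kq\big(\dd^k\big)=q(\dd)-\frac12\sum_k\big(\dd^k,\dd-\dd^k\big)\geq q(\dd)+\frac{pc}2.
\end{equation}
The direct sums of $p$ stable representations of dimension vectors $\dd^k$ form a subset of $M_\dd^{\rm sst}$ of dimension at most $\sum_k(1-q(\dd^k))\leq p-q(\dd)-pc/2\leq u$.

Stable representations are indecomposable. The non-stable representations with only scalar endomorphisms have free orbits, so by the first step their orbit spaces have dimension at most $u$. It remains to treat the set $Y_h$ of indecomposables whose endomorphism ring has dimension $h\geq2$.

Consider pairs $(x,f)$ of a point $x\in R_\dd$ and a non-zero nilpotent endomorphism $f$ of $x$. Let $\dd^k$ be the dimension vector of $\ker f^k/\ker f^{k-1}$; at least two of these are non-zero. They determine the conjugacy class of $f$. The centralizer of $f$ has dimension $\sum_k\sum_i(d_i^k)^2$, and the $x$ commuting with $f$ form a space of dimension $\sum_k\sum_{\alpha\colon i\to j}d_i^kd_j^k$. So the pairs with given $\dd^k$ form a variety of dimension $\dim G_\dd-\sum_kq(\dd^k)$.

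The endomorphism ring of $x\in Y_h$ is local, so its nilpotent elements form a space of dimension $h-1$. By \eqref{parts},
\[\dim Y_h+h-1\leq\dim G_\dd-q(\dd)-c.\]
The orbits in $Y_h$ have dimension $\dim G_\dd-h$. Hence their orbit spaces have dimension at most $1-q(\dd)-c\leq u$.
\end{proof}

We call $\dd$ \emph{$K$-deep} if $d_i\geq K$ and $(\dd,\bi)\leq-K$ for all $i\in Q_0$.

\begin{Lemma}\label{deep}
If $\dd$ is $K$-deep with $K\geq2$, then $c(\dd)\geq K/2$.
\end{Lemma}

\begin{proof}
Put $x_i=a_i/d_i$, and let $r_{ij}$ be the number of arrows between $i$ and $j$, in either direction. Expanding both sides shows that
\[-(\ba,\dd-\ba)=\sum_i-(\dd,\bi)\,d_ix_i(1-x_i)+\sum_{i<j}r_{ij}d_id_j(x_i-x_j)^2.\]
All summands are non-negative. If $0<a_i<d_i$ for some $i$, then $d_ix_i(1-x_i)\geq1/2$. Otherwise all $x_i$ are $0$ or $1$, and since $Q$ is connected, some arrow joins vertices with different values.
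\end{proof}

The quiver $Q$ is wild if it is neither of Dynkin nor of extended Dynkin type, that is, if $q$ takes negative values. By the Perron--Frobenius theorem, the open cone of positive vectors $\mathbf x$ with $(\mathbf x,\bi)<0$ for all $i$ is then non-empty. It contains an integral vector $\mathbf x$ with an odd entry. The vectors $2^jl\,\mathbf x$, for all sufficiently large odd $l$, satisfy the hypotheses of the following theorem.

\begin{Theorem}\label{moduli}
Let $Q$ be a connected wild quiver, and let $j\geq3$. There is an integer $K$ with the following property. If $\dd$ is $K$-deep, and $2^j$ is the largest power of $2$ dividing $\gcd(\dd)$, then each of
\[\big[M_\dd^{\rm st}\big],\qquad\big[M_\dd^{\rm sst}\big],\qquad[\mathrm{Ind}_\dd]\]
has non-zero defect. In particular, none of them is a polynomial in $\LL$, in $K_0(\mathrm{Var}_\CC)$ or in $\MM$.
\end{Theorem}

\begin{proof}
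By Theorem~\ref{large} with $s=|Q_0|$, the main term in Lemma~\ref{approx} is non-zero of degree $\kappa-2q(\dd)$ once $K$ is large. By Lemma~\ref{deep}, we can increase $K$ so that $c(\dd)\geq2$ and $c(\dd)>2-\kappa$. The error term then has smaller degree.
\end{proof}

\begin{Corollary}\label{kac}
For every wild quiver, there are infinitely many dimension vectors for which the indecomposable complex representations admit no cell decomposition. For these dimension vectors, neither $M_\dd^{\rm st}$ nor $M_\dd^{\rm sst}$ has a stratification into products of affine spaces and tori.
\end{Corollary}

\subsection{Examples}

\begin{enumerate}\itemsep=2pt
\item[(1)] For the quiver with one vertex and two loops, $M_d^{\rm sst}$ is the spectrum of the ring of invariants of pairs of $d\times d$ matrices. The vector $d$ is $d$-deep. So for all large $d\equiv8\pmod{16}$, the motive of this quotient is not a polynomial in $\LL$, although the motive of the nullcone is one \cite{GR}.

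\item[(2)] For the Kronecker quiver with three arrows, the vector $(d,d)$ is $d$-deep. For all large $d\equiv8\pmod{16}$, the projective variety $M_{(d,d)}^{\rm sst}$ has no affine paving.

\item[(3)] For the quiver with one vertex and $m$ loops, we obtain explicit counterexamples in dimension $d=8$, which only need Section~\ref{s2} and Lemma~\ref{approx}. We apply \eqref{quot} to the adjoint representation $\PGL_8\subset\GL_{63}$. By Theorem~\ref{main}, $\delta\beta(8)$ is a non-zero polynomial divided by a polynomial of degree $2\cdot63^2=7938$. So the main term in Lemma~\ref{approx} has degree at least $128m-7938$. Since $c(8)=14(m-1)$, the error term has degree at most $114m-112$. Hence, for $m\geq560$, the indecomposable $m$-tuples of $8\times8$ matrices admit no cell decomposition, and the motive of the moduli space of simple tuples is not a polynomial in $\LL$.
\end{enumerate}

\end{document}
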